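# Lifshitz tails and localization for sign-indefinite alloy models, with and without reflection symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Klopp and Nakamura proved Lifshitz tails for alloy models with a sign-changing single-site potential, assuming reflection symmetry and a non-degeneracy condition. We remove both assumptions. For a model with $k$ reflection symmetries, $0\le k\le d$, and any non-Bernoulli coupling law, we prove $N(E_-+\varepsilon)\le\exp(-c\,\varepsilon^{-k/2}|\log\varepsilon|^{d-k})$. Examples show that this is optimal for every $d$ and $k$. Under full symmetry we determine the order of $\log N$ also in the degenerate case, confirming the expected exponent $d/2$. We deduce localization at the bottom of the spectrum for every nonzero compactly supported single-site potential and every compactly supported Hölder continuous coupling law.

## 1. Introduction

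### 1.1 The model

Let $Q=(-\frac12,\frac12)^d$ and $Q_\gamma=\gamma+Q$. Let $p=2$ if $d\le3$ and $p>d/2$ if $d>3$. All functions are real valued. On $L^2(\mathbb R^d)$ consider

$$H_\omega=-\Delta+W+\sum_{\gamma\in\mathbb Z^d}\sum_{i=1}^m\omega_{\gamma,i}V_i(x-\gamma).\tag{1}$$

Here $W\in L^p_{\rm loc}$ is $\mathbb Z^d$-periodic, and the $V_i\in L^p$ are nonzero and compactly supported. No sign condition is imposed. The couplings $\omega_{\gamma,i}$ are i.i.d. with a compactly supported law $\mu$, and $a=\min\operatorname{supp}\mu<b=\max\operatorname{supp}\mu$. The usual alloy model is the case $m=1$.

We write $E_-$ for the bottom of the almost sure spectrum and $N$ for the integrated density of states. We write $\Lambda_L$ for an open cube made of $L^d$ cells $Q_\gamma$, and $\lambda^D(\Lambda)$ for the lowest Dirichlet eigenvalue on $\Lambda$. Constants $c,C>0$ depend only on the model.

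### 1.2 Previous results

Suppose that $m=1$, that $V=V_1$ is supported in $Q$, and that $V$ and $W$ are even in every variable. Let $e(t)$ be the lowest Neumann eigenvalue of $-\Delta+W+tV$ on $Q$.

* If $e(a)\ne e(b)$, Klopp and Nakamura [KN1, Theorem 0.1] proved
$$\limsup_{\varepsilon\downarrow0}\frac{\log|\log N(E_-+\varepsilon)|}{\log\varepsilon}\le-\frac d2-\alpha_+,\tag{2}$$
where $\alpha_+=-\frac12\liminf_{\delta\downarrow0}\log|\log\mu([t_*-\delta,t_*+\delta])|/\log\delta$ and $t_*$ is the endpoint minimizing $e$. They deduced localization when $\mu$ has an absolutely continuous density.
* If $e(a)=e(b)$, there are Bernoulli examples with $N(E_-+\varepsilon)\asymp\varepsilon^{d/2}$ [KN1, Theorem 0.5]. The sequel [KN2] treats this degenerate case, and models with finitely many cell potentials. Apart from such exceptions, it obtains (2) with $-\frac12$ on the right. The value $-\frac d2$ is expected there, and again in [KLNS].

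Without symmetry, the low-energy estimates known to me for bounded couplings are perturbative. They require weak disorder [Kl2, BGV, BTV] or a small negative part of $V$ [Ve]; see [LPTV] for lattice models. Wegner estimates for general sign-changing $V$ were proved in [Kl1, HK], for laws with a sufficiently regular density.

### 1.3 New results

Call the direction $j$ *symmetric* if $W$ and all $V_i$ are even in $x_j$, and all $V_i$ vanish for $|x_j|>\frac12$. Put
$$\rho(\delta)=\mu\big([a,a+\delta]\cup[b-\delta,b]\big).$$

**Theorem 1.** *Let $0\le k\le d$ and let the directions $1,\dots,k$ be symmetric. (For $k=0$ this is no assumption.) Suppose $\mu((a,b))>0$, and put*
$$\Theta(\varepsilon)=\varepsilon^{-k/2}\,|\log\varepsilon|^{d-k}\,|\log\rho(\sqrt\varepsilon)|.$$
*Then, for all small $\varepsilon>0$ and all $L\in\mathbb N$,*
$$N(E_-+\varepsilon)\le e^{-c\Theta(\varepsilon)},\qquad \mathbb P\big(\lambda^D(\Lambda_L)\le E_-+2\varepsilon\big)\le CL^de^{-c\Theta(\varepsilon)}.\tag{3}$$

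In particular, with no symmetry at all, $N(E_-+\varepsilon)$ vanishes faster than every power of $\varepsilon$ if $d\ge2$ or if $\mu(\{a,b\})=0$.

Under full symmetry we have a complete result, which includes Bernoulli laws and allows more general randomness. For $U\in L^p(Q)$, let $e(U)$ be the lowest Neumann eigenvalue of $-\Delta+U$ on $Q$, and $\varphi_U>0$ its eigenfunction. Distances between potentials are taken in $L^p(Q)$.

**Theorem 2.** *Let $H=-\Delta+\sum_\gamma U_\gamma(x-\gamma)$, where the $U_\gamma$ are i.i.d. with values in a bounded subset of $L^p(Q)$. Let $\mathcal Z$ be a nonempty finite subset of the support of their law. Assume that every $Z\in\mathcal Z$ is even in every variable and has $e(Z)=e_0$, and that*
$$e(U_0)\ge e_0+c\operatorname{dist}(U_0,\mathcal Z)\quad\text{a.s.}\tag{4}$$
*Put $g(\delta)=1+|\log\mathbb P(\operatorname{dist}(U_0,\mathcal Z)\le\delta)|$. Then $E_-=e_0$, and the following holds for small $\varepsilon$.*

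*(i) If $U_0\in\mathcal Z$ a.s. and the functions $\varphi_Z$, $Z\in\mathcal Z$, are proportional on $\partial Q$, then $N(E_-+\varepsilon)\asymp\varepsilon^{d/2}$.*

*(ii) In all other cases,*
$$c\,\varepsilon^{-d/2}g(C\varepsilon)\le-\log N(E_-+\varepsilon)\le C\varepsilon^{-d/2}g(c\varepsilon).$$

Part (i) is essentially [KN2, Theorem 1.3(ii)]. The new content is the upper bound on $N$ in (ii).

Every model of [KN1] satisfies (4), with $\mathcal Z$ the set of potentials $W+tV$ at the minimizing endpoints $t$. If $e(a)\neq e(b)$, this follows from the concavity of $e(t)$. If $e(a)=e(b)$, it follows from concavity and the strict inequality $e(\frac{a+b}2)>e(a)$. Indeed, in case of equality the positive ground state at the midpoint would be a ground state at both endpoints, forcing $V=0$.

So the exponent $d/2$ does not require $e(a)\ne e(b)$. When $e(a)\ne e(b)$ and the lower limit defining $\alpha_+$ is a limit, the exact exponent is $d/2+2\alpha_+$. Condition (4) also holds for every finite family whose minimizers are symmetric. Thus the exponent $1/2$ in [KN2, Theorem 1.3(i)] becomes $d/2$.

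For $k<d$, the logarithms in Theorem 1 cannot be improved.

**Theorem 3.** *Let $0\le k<d$. Let $0\neq v\in C_c^\infty(-\frac12,\frac12)$ be odd and nonnegative on $(0,\frac12)$. Take $W=0$, $m=d-k$ and $V_i(x)=v(x_{k+i})\mathbf 1_Q(x)$, so that the directions $1,\dots,k$ are symmetric. Then*
$$-\log N(E_-+\varepsilon)\asymp\begin{cases}\varepsilon^{-k/2}|\log\varepsilon|^{d-k}&\text{if $\mu$ is uniform on }\{-1,0,1\},\\ \varepsilon^{-k/2}|\log\varepsilon|^{d-k+1}&\text{if $\mu$ is uniform on }[-1,1].\end{cases}$$

Taking $k=d-1$, we see that the loss of one symmetry can destroy the exponent $d/2$ even when $m=1$. Localization nevertheless survives the loss of all symmetries.

**Theorem 4.** *Consider any model (1), and let $S(\eta)=\sup_t\mu([t,t+\eta])$.*

*(a) There is $\varepsilon_0>0$ such that, for $E\le E_-+\varepsilon_0$, $0<\eta\le\varepsilon_0$ and every cube $\Lambda$ of side $L\geq1$, the Dirichlet restriction $H^D_{\omega,\Lambda}$ satisfies*
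$$\mathbb P\big(\operatorname{dist}(\sigma(H^D_{\omega,\Lambda}),E)\le\eta\big)\le CL^{4d}S(\eta).$$

*(b) Suppose $S(\eta)\le C\eta^\nu$ for some $\nu>0$. Then, in some interval $I=[E_-,E_-+\varepsilon_1]$ with $\varepsilon_1>0$, the spectrum is almost surely pure point with exponentially decaying eigenfunctions. Moreover, for every $\zeta\in(0,1)$,*
$$\mathbb E\sup_t\big\|\mathbf 1_{Q_x}e^{-itH_\omega}\mathbf 1_I(H_\omega)\mathbf 1_{Q_y}\big\|_{\rm HS}^2\le C_\zeta e^{-|x-y|^\zeta}\qquad(x,y\in\mathbb Z^d).$$

Two questions are not settled here. Bernoulli laws without full symmetry are not covered. Also, the examples use $d-k$ single-site potentials per cell, so for $m=1$ and $k\le d-2$ I do not know whether Theorem 1 is optimal.

**Method.** The proof of Theorem 1 identifies neither $E_-$ nor a minimizing configuration. We write $H_\omega-E_-$ as an average of nonnegative operators. The variance of this average shows that a low-energy ground state is small at every site whose coupling is away from $a$ and $b$ (Section 3). Harnack's inequality spreads this smallness over distances of order $|\log\varepsilon|$. In a symmetric direction it spreads over distances of order $\varepsilon^{-1/2}$ (Sections 4 and 5). The use of the ground state representation along a symmetric direction comes from [KN2].

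## 2. Preliminaries

All potentials $U$ below obey a fixed bound on $\sup_\gamma\|U\|_{L^p(Q_\gamma)}$. Write $q_U(f,\phi)=\int(\nabla f\cdot\nabla\phi+Uf\phi)$ and $q_U(f)=q_U(f,f)$. For the potential in (1) we write $q_\omega$. A *torus* is $\prod_j\mathbb R/L_j\mathbb Z$ with $L_j\in\mathbb N$. We use three standard facts.

**Form bounds.** By the Sobolev inequality,
$$\int_Q|U|f^2\le C\|U\|_{L^p(Q)}\|f\|^2_{H^1(Q)},\qquad \|f\|_{H^1}^2\le2q_U(f)+C\|f\|^2.\tag{5}$$
The second bound holds on each cell, hence on unions of cells. So the Dirichlet operator on a cube of side $L\geq 1$ has at most $CL^d$ eigenvalues in $(-\infty,1]$.

**Harnack's inequality** [AS]. Positive weak solutions of $(-\Delta+U)\Phi=\lambda\Phi$ on $\mathbb R^d$, with $\lambda$ in a fixed bounded set, are continuous and satisfy
$$\Phi(x)\le Ce^{C|x-y|}\Phi(y).\tag{6}$$
The ground state on a torus is simple and positive. Its eigenvalue is bounded, by (5) and the constant trial function. Thus (6) applies to it, with constants independent of the torus.

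**Ground state representation.** Let $\Phi$ be such a solution, and let $f\in H^1$ be bounded and compactly supported. Testing the equation with $f^2/\Phi$ gives
$$q_U(f)=\lambda\|f\|^2+\int\Phi^2|\nabla(f/\Phi)|^2.\tag{7}$$
On a bounded domain where $\Phi$ solves the weak Neumann problem, (7) holds for all bounded $f\in H^1$.

In model (1) we normalize $E_-=0$, except in Section 7. Then
$$H_\omega\ge0\quad\text{for every configuration with values in }[a,b].\tag{8}$$
Indeed, for $f\in C_c^\infty$, the number $q_\omega(f)$ is an affine function of finitely many couplings. It is nonnegative almost surely, hence when all couplings lie in $\{a,b\}$, hence when they lie in $[a,b]$. Inequality (8) also holds on every torus: apply (7) to the periodic ground state times a slowly varying cutoff.

The next lemma holds for the models of both Theorem 1 and Theorem 2.

**Lemma 5.** *(a) Suppose $\mathbb P(\lambda^D(\Lambda_L)\le2\varepsilon)\le CL^de^{-T(\varepsilon)}$ for all $L$ and all small $\varepsilon$. Assume that $T(\varepsilon)/|\log\varepsilon|\to\infty$, or that $d=1$ and $T(\varepsilon)\to\infty$. Then $N(\varepsilon)\le e^{-T(\varepsilon)/3}$ for small $\varepsilon$.*

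*(b) Let $B$ be a box made of cells, let $0<\varepsilon\le1$, and let $U$ denote the random potential. Suppose $q_{U^*}(f)\le\frac\varepsilon2\|f\|^2$ for some deterministic $U^*$ and some nonzero $f\in H^1_0(B)$. Then*
$$N(\varepsilon)\ge|B|^{-1}\,\mathbb P\big(\|U-U^*\|_{L^p(Q_\gamma)}\le c\varepsilon\text{ for all }Q_\gamma\subset B\big).$$

*Proof.* (a) For even $L$, choose $\chi_n\in C_c^\infty(n+\Lambda_L)$, $n\in\frac L2\mathbb Z^d$, with $\sum\chi_n^2=1$ and $\sum|\nabla\chi_n|^2\le CL^{-2}$. Take $L\asymp\varepsilon^{-1/2}$ so that the last bound is at most $\varepsilon/2$. The map $f\mapsto(\chi_nf)_n$ is an $L^2$ isometry, and the IMS formula gives
$$\sum_nq_U(\chi_nf)\le q_U(f)+\tfrac\varepsilon2\|f\|^2.$$
By min–max, the number of Dirichlet eigenvalues $\le\frac32\varepsilon$ of a large cube is at most the total number of Dirichlet eigenvalues $\le2\varepsilon$ of the cubes $n+\Lambda_L$ meeting it. Taking expectations and the infinite-volume limit gives
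$$N(\varepsilon)\le C\,\mathbb P(\lambda^D(\Lambda_L)\le2\varepsilon)\le C\varepsilon^{-d/2}e^{-T(\varepsilon)}.$$
This proves the first case.

If $d=1$, an extra Dirichlet condition at one point lowers the counting function by at most one. Hence $N(\varepsilon)\le L^{-1}+CLe^{-T(\varepsilon)}$ for every $L$. Take $L=\lceil e^{T(\varepsilon)/2}\rceil$.

(b) By (5), $\|f\|_{H^1}^2\le C\|f\|^2$, and on the stated event $q_U(f)\le\varepsilon\|f\|^2$. Dirichlet bracketing gives $N(\varepsilon)\ge|B|^{-1}\mathbb P(\lambda^D(B)\le\varepsilon)$. ∎

## 3. A variance inequality

Fix an integer $L_0$ such that the open cube $B_0$ of side $L_0/2$, centred at $0$, contains the supports of all $V_i$. Consider model (1) on a torus $\mathbb T$ with sides at least $L_0$, and with arbitrary couplings in $[a,b]$. Let $\psi>0$ be the normalized ground state and $\lambda\ge0$ its eigenvalue. Put
$$w(\gamma)=\int_{Q_\gamma}\psi^2,\qquad\text{so that}\quad\sum_\gamma w(\gamma)=1.$$

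**Lemma 6.** *With $C$ independent of $\mathbb T$ and $\omega$,*
$$\sum_\gamma(\omega_{\gamma,1}-a)(b-\omega_{\gamma,1})\,w(\gamma)\le C\lambda.$$

*Proof.* Write $\alpha=(\gamma,i)$ and $V_\alpha=V_i(\cdot-\gamma)$. Keep $\omega$ fixed. Let $\xi_\alpha\in\{a,b\}$ be independent auxiliary random variables with $\mathbb E'\xi_\alpha=\omega_\alpha$. Their variances are $\sigma_\alpha=(\omega_\alpha-a)(b-\omega_\alpha)$.

By (8), every form $q_\xi$ is nonnegative. The Cauchy–Schwarz inequality for this form and (5) give
$$q_\xi(\psi,\phi)^2\le q_\xi(\psi)\,q_\xi(\phi)\le Cq_\xi(\psi)\|\phi\|_{H^1}^2.$$
So, in the Hilbert space $H^{-1}=H^1(\mathbb T)^*$, we have $\|q_\xi(\psi,\cdot)\|_{H^{-1}}^2\le Cq_\xi(\psi)$. Now
$$q_\xi(\psi,\cdot)=q_\omega(\psi,\cdot)+\sum_\alpha(\xi_\alpha-\omega_\alpha)V_\alpha\psi.$$
Take the expectation of the squared norm. The cross terms vanish, and $\mathbb E'q_\xi(\psi)=q_\omega(\psi)=\lambda$. Therefore
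$$\sum_\alpha\sigma_\alpha\|V_\alpha\psi\|_{H^{-1}}^2\le C\lambda.\tag{9}$$

It remains to prove $\|V_{\gamma,1}\psi\|_{H^{-1}}^2\ge c\,w(\gamma)$. By (6), there is a fixed $C_0$ such that $w(\gamma)^{-1/2}\psi(\cdot+\gamma)$ belongs to
$$\mathcal K=\{u\in L^\infty(B_0):C_0^{-1}\le u\le C_0\}.$$
This set is weak-∗ compact. The function
$$u\longmapsto\sup\Big\{\int V_1u\phi:\ \phi\in C_c^\infty(B_0),\ \|\phi\|_{H^1}\le1\Big\}$$
is weak-∗ lower semicontinuous, because $V_1\phi\in L^1$. It is strictly positive on $\mathcal K$, because $V_1u\ne0$. So it has a positive minimum on $\mathcal K$. The translates $\phi(\cdot-\gamma)$ are test functions on $\mathbb T$, which gives the required bound. ∎

In particular, the set $G=\{\gamma:a+\delta<\omega_{\gamma,1}<b-\delta\}$ satisfies
$$\sum_{\gamma\in G}w(\gamma)\le C\lambda/\delta.\tag{M}$$

## 4. Slow variation in a symmetric direction

Fix a direction $j$ and write $x=(x_j,y)$.

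**Lemma 7.** *Let $D=(-\frac12,\frac12)\times Y$. Assume either that $Y$ is a $(d-1)$-dimensional torus and $U$ is even in $x_j$, or that $D=Q$ and $U$ is even in every variable. Let $\Phi$ be the ground state on the torus obtained by identifying opposite faces of $D$.*

*Then $\Phi$ is also the Neumann ground state on $D$. If its eigenvalue is nonnegative, then every bounded $f\in H^1(D)$ satisfies*
$$\int_Y\big|f(\tfrac12,y)-f(-\tfrac12,y)\big|^2dy\le Cq_U(f),$$
*with $C$ independent of $Y$.*

*Proof.* By simplicity, $\Phi$ is invariant under the assumed reflections. So both sides of the weak eigenvalue equation are unchanged when a test function in $H^1(D)$ is averaged over these reflections. The average has equal traces on opposite faces, and is therefore a test function on the torus. Thus $\Phi$ solves the weak Neumann problem. Being positive, it is the Neumann ground state.

Since $\Phi(\frac12,y)=\Phi(-\frac12,y)$,
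$$f(\tfrac12,y)-f(-\tfrac12,y)=\Phi(\tfrac12,y)\int_{-1/2}^{1/2}\partial_j(f/\Phi)\,dx_j.$$
By (6), the square of this is at most $C\int\Phi^2|\partial_j(f/\Phi)|^2dx_j$. Integrate in $y$ and use (7). ∎

Let $\tau_j(\gamma)$ be the $L^2$ norm of $\psi$ on the face $x_j=\gamma_j-\frac12$ of $Q_\gamma$. If $d=1$, this is the value of $\psi$ at that point. By (6),
$$c\,w(\gamma)\le\tau_j(\gamma)^2\le Cw(\gamma).\tag{10}$$

Suppose the direction $j$ is symmetric, and cut $\mathbb T$ into the slabs $|x_j-n|<\frac12$. The potential in a slab is even about its midplane and involves only the couplings with $\gamma_j=n$. Its periodic extension is again a potential of the form (1). By (8), Lemma 7 applies to the restriction of $\psi$ to each slab. The slab energies add up to $\lambda$. Using the reverse triangle inequality on each face, we obtain
$$\sum_\gamma|\tau_j(\gamma+\mathbf e_j)-\tau_j(\gamma)|^2\le C\lambda.\tag{S}$$

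## 5. Proof of Theorem 1

Let $\ell,r\in\mathbb N$. Suppose that $\ell$ divides $L_j$ for $j\le k$, and $r$ divides $L_j$ for $j>k$. Partition the lattice sites of $\mathbb T$ into *blocks*, with side $\ell$ in the first $k$ directions and side $r$ in the others.

Within a block, a *fibre* is obtained by fixing the first $k$ coordinates, and a *sheet* by fixing the last $d-k$. A block has $\ell^k$ fibres, and each of them meets each sheet of the block in exactly one site.

**Lemma 8.** *Let $\psi$ be the normalized positive ground state of $-\Delta+U$ on $\mathbb T$, with eigenvalue $\lambda$. Assume (S) for $j\le k$, and (M) for some set $G$ and some $\delta>0$. If, in every block, at least $\theta\ell^k$ fibres meet $G$, then*
$$\lambda\ge\frac{c\,\theta}{\ell^2+\delta^{-1}e^{Cr}}.$$

*Proof.* For $j\le k$, let $A_j$ be the operator that averages a function of $\gamma$ over the $\ell$ sites in the same block and on the same line in direction $j$. Put $D_j(\gamma)=|\tau_j(\gamma+\mathbf e_j)-\tau_j(\gamma)|^2$. For $\gamma,\gamma'$ on one such segment, Cauchy–Schwarz gives
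$$\tau_j(\gamma')^2\le2\tau_j(\gamma)^2+2\ell^2(A_jD_j)(\gamma).$$
Averaging over $\gamma'$ and using (10), we get the pointwise inequality
$$A_jw\le Cw+C\ell^2A_jD_j.$$

Each $A_j$ preserves positivity and total sums. Let $A=A_1\cdots A_k$, which averages over sheets and is the identity if $k=0$. Iterating the last inequality and using (S), we find
$$Aw\le Cw+\ell^2F,\qquad F\ge0,\qquad\sum_\gamma F(\gamma)\le C\lambda.\tag{11}$$

Let $G'$ be the union of the fibres that meet $G$. It contains at least a fraction $\theta$ of every sheet, and $Aw$ is constant on sheets. Hence $\sum_{G'}Aw\ge\theta$.

A fibre has at most $r^d$ sites and diameter at most $\sqrt d\,r$. So (6) and (M) give
$$\sum_{G'}w\le e^{Cr}\sum_Gw\le Ce^{Cr}\lambda/\delta.$$
Summing (11) over $G'$ now yields $\theta\le C(\delta^{-1}e^{Cr}+\ell^2)\lambda$. ∎

We also need an elementary estimate. For each $\rho_0\in(0,1)$ there is $\theta>0$ with the following property. If $n$ independent trials each fail with probability at most $s\le\rho_0$, then
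$$\mathbb P(\text{fewer than }\theta n\text{ successes})\le s^{n/2}.\tag{12}$$
Indeed, choose $\theta\le\frac14$ so small that $\theta^{-\theta}(1-\theta)^{-(1-\theta)}\le\rho_0^{-1/4}$. The probability is then at most $\sum_{i\le\theta n}\binom ni s^{3n/4}\le\rho_0^{-n/4}s^{3n/4}\le s^{n/2}$.

*Proof of Theorem 1.* Since $\mu((a,b))>0$, there is $\rho_0<1$ with $\rho(\delta)\le\rho_0$ for all small $\delta$. Take $\theta$ from (12), and set
$$\delta=\sqrt\varepsilon,\qquad\ell=\lfloor c_1\varepsilon^{-1/2}\rfloor,\qquad r=\lfloor c_1|\log\varepsilon|\rfloor.$$
If $c_1$ is a sufficiently small constant, the lower bound in Lemma 8 exceeds $2\varepsilon$ for all small $\varepsilon$.

Given $L$, let $L_j$ be the least multiple of the $j$-th block side that is at least $L+L_0$. The resulting torus has at most $(L+L_0)^d$ blocks. Give it i.i.d. couplings. The sites whose potentials meet $\Lambda_L$ are distinct in this torus, so the potential on $\Lambda_L$ has its original law. Extension by zero gives $\lambda^D(\Lambda_L)\ge\lambda$.

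Let $G$ be as in Section 3. The fibres miss $G$ independently, each with probability $\rho(\delta)^{r^{d-k}}$. By (M), (S), Lemma 8 and (12),
$$\mathbb P(\lambda^D(\Lambda_L)\le2\varepsilon)\le(L+L_0)^d\rho(\delta)^{\ell^kr^{d-k}/2}\le CL^de^{-c\Theta(\varepsilon)}.$$
Finally, $\Theta(\varepsilon)\to\infty$ always, and $\Theta(\varepsilon)/|\log\varepsilon|\to\infty$ if $d\ge2$. Lemma 5(a) gives the bound on $N$. ∎

## 6. Proof of Theorem 2

Normalize $e_0=0$. Neumann bracketing gives $H\ge0$. By Lemma 7, each $\varphi_Z$ extends to a positive, continuous, periodic solution at energy zero.

**Lower bound on $N$.** Some $Z\in\mathcal Z$ satisfies
$$\mathbb P(\|U_0-Z\|_p\le c\varepsilon)\ge|\mathcal Z|^{-1}\,\mathbb P(\operatorname{dist}(U_0,\mathcal Z)\le c\varepsilon).$$
Let $U^*$ be the periodic extension of $Z$. Let $f=\chi\varphi_Z$, where $\chi$ is a fixed smooth bump rescaled to a cube of side $\lceil C\varepsilon^{-1/2}\rceil$. By (7), $q_{U^*}(f)\le\frac\varepsilon2\|f\|^2$. Lemma 5(b) gives $-\log N(\varepsilon)\le C\varepsilon^{-d/2}g(c\varepsilon)$. This is finite, so $E_-=0$.

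**Upper bound on $N$ in (ii).** Let $Z_\gamma\in\mathcal Z$ be closest to $U_\gamma$, at distance $\delta_\gamma$. These distances are bounded. By (4) and (5), $\delta_\gamma\|f\|_{H^1(Q)}^2\le Cq_{U_\gamma}(f)$. Using (5) again, we obtain the following variant of [KN1, Lemma 2.1]:
$$q_{Z_\gamma}(f)+\delta_\gamma\|f\|^2\le Cq_{U_\gamma}(f),\qquad f\in H^1(Q).\tag{13}$$
Let $\psi$ be the ground state on a torus. Applying (13) and Lemma 7 in each cell shows that (S) holds in all directions. We use Lemma 8 with $k=d$, $r=1$ and $\ell=2\lfloor c_1\varepsilon^{-1/2}\rfloor$. There are two cases.

*Case 1: $\mathbb P(U_0\in\mathcal Z)<1$.* Let $\delta=C_1\varepsilon$ and $G=\{\gamma:\delta_\gamma>\delta\}$. Then (13) gives (M). Sites lie outside $G$ independently with probability $s=\mathbb P(\delta_0\le C_1\varepsilon)$, which is bounded away from $1$ for small $\varepsilon$. Choose $c_1$ small and $C_1$ large. The argument of Section 5 gives
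$$\mathbb P(\lambda^D(\Lambda_L)\le2\varepsilon)\le CL^ds^{\ell^d/2}\le CL^d\exp\big(-c\varepsilon^{-d/2}g(C_1\varepsilon)\big).$$

*Case 2: $U_0\in\mathcal Z$ a.s., and some ratio $\varphi_Z/\varphi_{Z'}$ is not constant on $\partial Q$.* Here $g=1$, and $Z,Z'$ occur with positive probability. The ratio is even in each variable, so $d\ge2$. It is continuous and $\partial Q$ is connected, so it is nonconstant on some face $x_j=\frac12$.

Consider the Neumann operator on two adjacent cells $Q_\gamma$ and $Q_{\gamma+\mathbf e_j}$ carrying $Z$ and $Z'$. Its lowest eigenvalue is strictly positive. Indeed, a zero mode would restrict to multiples of $\varphi_Z$ and $\varphi_{Z'}$ with equal traces on the common face, which is impossible.

Therefore (M) holds with $\delta=1$ for
$$G=\{\gamma:\ \gamma_j\text{ even},\ U_\gamma=Z,\ U_{\gamma+\mathbf e_j}=Z'\}.$$
Each block provides $\ell^d/2$ independent trials with a fixed positive probability of success. Lemma 8, with $\theta/2$ in place of $\theta$, and (12) give
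$$\mathbb P(\lambda^D(\Lambda_L)\le2\varepsilon)\le CL^d\exp(-c\varepsilon^{-d/2}).$$

In both cases Lemma 5(a) completes the proof of (ii).

**Part (i).** We follow [KN1, KN2]. Normalize the $\varphi_Z$ to agree on $\partial Q$. They glue to a weak solution of $H\Phi=0$ with $c\le\Phi\le C$. Multiplication by $\Phi$ is a bijection of the form core $H_0^1(\Lambda_L)\cap L^\infty$. By (7) and min–max, the Dirichlet eigenvalues of $H$ and of $-\Delta$ on $\Lambda_L$ are comparable, uniformly in $L$. Hence $N(\varepsilon)\asymp\varepsilon^{d/2}$. ∎

## 7. Proof of Theorem 3

Theorem 1 gives the upper bounds on $N$. For the lower bounds we glue Neumann ground states. Baker, Loss and Stolz [BLS] used this mechanism for the one-dimensional displacement model.

Let $e_*$ and $\varphi>0$ be the Neumann ground state energy and ground state of $-d^2/dx^2+v$ on $(-\frac12,\frac12)$. Since $v$ is odd, $\tilde\varphi(x)=\varphi(-x)$ is the ground state for $-v$, with the same energy. By concavity, the Neumann ground state energy for $tv$ is at least $e_*$ when $|t|\le1$. Neumann bracketing and separation of variables give $E_-\ge me_*$.

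The Wronskian $J=\varphi'\tilde\varphi-\varphi\tilde\varphi'$ vanishes at $\pm\frac12$ and satisfies $J'=2v\varphi\tilde\varphi$. By the sign condition on $v$, we have $J\le0$ and $J\not\equiv0$. So $\varphi/\tilde\varphi$ is nonincreasing and nonconstant. Comparing its endpoint values gives
$$\kappa:=\varphi(\tfrac12)/\varphi(-\tfrac12)<1.$$

Define $h(x)=\kappa^n\varphi(x-n)$ for $|x-n|\le\frac12$, $n=0,1,2,\dots$, and extend $h$ evenly about $-\frac12$. Then $h$ is positive and $C^1$, it satisfies $h(x)\le C\kappa^{|x|}$, and
$$-h''+\sum_{n\in\mathbb Z}s_nv(x-n)\,h=e_*h,\qquad s_n=\begin{cases}1,&n\ge0,\\-1,&n<0.\end{cases}$$
Put $\omega^*_{\gamma,i}=s_{\gamma_{k+i}}$ and $\Psi(x)=\prod_{j>k}h(x_j)$. Then $H_{\omega^*}\Psi=me_*\Psi$.

Fix $\chi_0\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and let
$$f(x)=\Psi(x)\prod_{j\le k}\chi_0(x_j/\ell)\prod_{j>k}\chi_0(x_j/r).$$
By (7),
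$$q_{\omega^*}(f)-me_*\|f\|^2\le C(\ell^{-2}+\kappa^r)\|f\|^2.$$
Since $H_{\omega^*}\ge E_-$ by (8), letting $\ell,r\to\infty$ shows that $E_-=me_*$.

Now take $\ell=\lceil C\varepsilon^{-1/2}\rceil$ and $r=\lceil C|\log\varepsilon|\rceil$, and apply Lemma 5(b) to $H_\omega-E_-$. The box involves at most $C\ell^kr^{d-k}$ couplings. Each is within $c\varepsilon$ of its value in $\omega^*$ with probability $\mu([1-c\varepsilon,1])$. Hence
$$-\log N(E_-+\varepsilon)\le C\varepsilon^{-k/2}|\log\varepsilon|^{d-k}\,\big|\log\mu([1-c\varepsilon,1])\big|.$$
This gives both assertions. ∎

## 8. Proof of Theorem 4

**(a) The Wegner estimate.** Let $t_0=(a+b)/2$, and let $\bar\omega$ be the constant configuration $t_0$. By Lemma 6, the periodic ground state energy of $H_{\bar\omega}$ is positive. By (7), $H_{\bar\omega}\ge3\varepsilon_0$ on $\mathbb R^d$ for some $\varepsilon_0\in(0,\frac12)$.

Let $\psi$ be a normalized eigenfunction of $H^D_{\omega,\Lambda}$ with eigenvalue in $[E-\eta,E+\eta]$. As in [Kl1, HK], we start from
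$$\sum_\alpha(\omega_\alpha-t_0)\int V_\alpha\psi^2=q_\omega(\psi)-q_{\bar\omega}(\psi)\le-\varepsilon_0.$$
At most $CL^d$ indices contribute. So for one of them, $|\int V_\alpha\psi^2|\ge\beta:=cL^{-d}$.

Fix $\alpha$ and all couplings except $t=\omega_\alpha$, and write $q_t$ for the Dirichlet form. Let $T_\pm$ be the set of $t\in[a,b]$ for which some normalized eigenfunction has eigenvalue in $[E-\eta,E+\eta]$ and satisfies $\pm\int V_\alpha\psi^2\ge\beta$. By compactness these conditions are closed in the couplings, hence measurable. By Fubini's theorem and a union bound over $\alpha$, it suffices to prove
$$\mu(T_\pm)\le CL^{3d}S(\eta).\tag{14}$$

Choose an integer $n\le CL^d$ such that $q_t$ has fewer than $n$ eigenvalues $\le1$ for every $t\in[a-1,b+1]$. Put $s=C_1n\eta/\beta$ with $C_1$ large, and suppose first that $s\le1$. We claim that $T_+$ does not contain $n$ points $t_1,\dots,t_n$ at mutual distances at least $s$.

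Suppose it does. Let $\psi_i,\lambda_i$ be corresponding eigenfunctions and eigenvalues, and put $v_{ij}=\int V_\alpha\psi_i\psi_j$. Subtracting the eigenvalue equations gives
$$(t_i-t_j)v_{ij}=(\lambda_i-\lambda_j)\langle\psi_i,\psi_j\rangle.$$
So $|v_{ij}|\le2\eta/s$ for $i\ne j$. Consider the symmetric matrix
$$M_{ij}=q_{a-1}(\psi_i,\psi_j)-E\langle\psi_i,\psi_j\rangle=(\lambda_i-E)\langle\psi_i,\psi_j\rangle-(t_i-a+1)v_{ij}.$$
Since $s\le1$, we have $\eta\le\beta/(C_1n)$. Therefore
$$M_{ii}\le\eta-\beta\le-\beta/2,\qquad|M_{ij}|\le C\eta/s=\frac{C\beta}{C_1n}\quad(i\ne j).$$
For large $C_1$, the matrix $M$ is negative definite. Then the $\psi_i$ are linearly independent, and by min–max $q_{a-1}$ has at least $n$ eigenvalues below $E$. This contradiction proves the claim.

It follows that $T_+$ is covered by fewer than $n$ intervals of length $2s$. The same argument, with $b+1$ in place of $a-1$, applies to $T_-$. If $s>1$, a bounded number of such intervals covers $[a,b]$. In either case
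$$\mu(T_\pm)\le CnS(2s)\le Cn(1+2s/\eta)S(\eta)\le CL^{3d}S(\eta).$$
This is (14).

**(b) Localization.** We use the following standard consequence of the bootstrap multiscale analysis of Germinet and Klein [GK1]. See [GK2, Theorem A.1] and [K] for its structural hypotheses, which hold for (1) regardless of signs. See [DS, KLNS] for the use of Hölder-type Wegner estimates.

> Assume that, for $E$ near $E_-$, large cubes $\Lambda$ of side $L$ and small $\eta$, one has $\mathbb P(\operatorname{dist}(\sigma(H^D_{\omega,\Lambda}),E)\le\eta)\le CL^A\eta^\nu$ for some $A,\nu>0$. Assume also that $\mathbb P(\lambda^D(\Lambda_L)\le E_-+L^{-1})$ decays faster than every power of $L$. Then the conclusions of Theorem 4(b) hold.

The second assumption supplies the initial scale. By the Combes–Thomas estimate, a gap $L^{-1}$ bounds the resolvent at $E_-$ by $CLe^{-c\sqrt L}$ between sets at distance of order $L$.

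The first assumption is part (a). For the second, note that $\mu((a,b))=1$ and $\rho(\delta)\le C\delta^\nu$. Theorem 1, with $k=0$ and $\varepsilon=1/(2L)$, gives
$$\mathbb P\big(\lambda^D(\Lambda_L)\le E_-+L^{-1}\big)\le CL^d\exp\big(-c(\log L)^{d+1}\big).$$
This decays faster than every power of $L$ for all $d\ge1$. ∎
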